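# Finite-volume hyperbolic Coxeter polytopes have dimension at most 37

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that ℍⁿ has no discrete reflection group of finite covolume when n ≥ 38. The best previous bound on the dimension was 57. The proof uses no computer enumeration.

## 1. Introduction

In which dimensions does ℍⁿ contain a Coxeter polytope of finite volume? Examples are known for n ≤ 19 [KV] and for n = 21 [Bo]. The previous general upper bounds are:

- n ≤ 995, by Prokhorov [P] and Khovanskii [Kh] (1986);
- n ≤ 81, by Guo and Zheng [GZ] (2026);
- n ≤ 57, by Kolpakov [Ko] (2026), with a computer-assisted proof.

Better bounds hold in special classes. Compact polytopes satisfy n ≤ 29 [V1], improved to n ≤ 17 in [Ko]. Noncompact arithmetic ones satisfy n ≤ 21 [E].

**Theorem.** *If P ⊂ ℍⁿ is a Coxeter polytope of finite volume, then n ≤ 37.*

The largest possible dimension therefore lies between 21 and 37. We do not determine it.

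One part of our argument resembles the idea behind Burcroff's dimension bound for compact 3‑free polytopes [Bu], which goes back to Vinberg [V1]. A triangular 2‑face forces its facets into one small minimal hyperbolic diagram. For other 2‑faces, one uses the fact that two hyperbolic diagrams must be joined. We use a similar, metric dichotomy and apply it at a single vertex, the one farthest from an interior point.

Kolpakov [Ko] uses a farthest vertex, and the resulting sum over diagram components, for compact polytopes. His finite-volume bound, like the earlier ones, comes from counting faces. What is new here is a version of the farthest-vertex method that works in the presence of cusps (§3), and the local estimates it requires (§§4–6).

## 2. Background

Write P = {x ∈ ℍⁿ : (x,α) ≤ 0 for all α ∈ Σ}. Here Σ ⊂ ℝ^{n,1} is the finite set of outward facet normals, scaled so that (α,α) = 2. We call them *roots* or *nodes*. The *norm* of a vector x is (x,x).

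For distinct roots, c(α,β) = −(α,β) equals 2cos(π/k) or is at least 2. So it is 0, 1, √2, or at least τ = (1+√5)/2.

A set of roots is *elliptic* if its Gram matrix is positive definite. It is *affine* if it is connected and its Gram matrix is singular and positive semidefinite. We use the following standard facts [V2], [H, §6.9].

**(F1)** The faces of codimension k that meet ℍⁿ correspond to the elliptic sets of k roots. Roots orthogonal to a common timelike vector form an elliptic set.

**(F2)** The roots orthogonal to an ideal vertex form a disjoint union of affine diagrams of total rank n−1. Every affine subdiagram occurs in this way. The cusp cross-section is the product of the corresponding Euclidean simplices. The edges at the ideal vertex are obtained by deleting one node from each affine diagram.

**(F3)** Faces are acute-angled: distinct facet normals of a face have nonpositive product. The orthogonal projection of a point of P to the plane of a face lies in that face.

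**(F4)** A linearly independent, minimal indefinite set of at least three roots is the diagram of a finite-volume Coxeter simplex. It has at most 10 nodes, and at most 5 if the simplex is compact. Those with at least 7 nodes are the diagrams Y⁺⁺, where

Y ∈ {A₅, A₆, A₇, B₅,…,B₈, D₅,…,D₈, E₆, E₇, E₈}.

The diagram Y⁺⁺ is obtained from the affine diagram Ỹ by joining a new node to the extending node by a simple edge.

### Weights

For an elliptic diagram with roots α_i, let ω_i be the dual basis of their span. A *weight* is a vector Σc_iω_i whose *labels* c_i are possible values of c. Its *support* is the union of the components on which it is nonzero.

Number the nodes of A_m, B_m and D_m from the end of the long tail. Then

$$(\omega_i,\omega_j)=i\,g_j\qquad(i\le j).\tag{2.1}$$

Here g_j = 1 − j/(m+1) for A_m, and g_j = 1 for B_m and D_m with j ≤ m−2.

In types B and D we use coordinates in which ω_k = (1^k,0,…,0) for k ≤ m−2. The last two weights are proportional to (1^{m−1},0) and (1^m) for B_m. For D_m they are the spin weights ½(1^{m−1},±1). We call ω₁ and ω_m the *end weights* of A_m.

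The following facts are read from the inverse Gram matrices of the finite types.

**(N1)** On a connected diagram of rank m, nonzero weights satisfy (ν,ν′) ≥ 1/(m+1) and |ν|² ≥ m/(m+1). Only end weights of A_m have norm less than 1. If m ≥ 12, the norm is m/(m+1), or 1, or at least 2 − 4/(m+1).

**(N2)** On any elliptic diagram, the norms strictly between 1 and 4/3 are as follows, with supports in brackets:

7/6 (A₁+A₂), 6/5 (A₄), 5/4 (A₁+A₃ or D₅), 13/10 (A₁+A₄), τ²/2 (A₁).

## 3. The farthest core point

Fix u in the interior of P. A *core point* is either a finite vertex of P, or the point nearest to u on an edge with two ideal ends. There are finitely many core points. Every edge contains one, and hence so does every face meeting ℍⁿ. Let v be a core point farthest from u.

**Proposition 3.1.** *If v is not a vertex, then n ≤ 32.*

*Proof.* Let δ, δ′ be the ends of the edge containing v, with (δ,δ′) = −1. Let S be the n−1 roots of this edge. Write u = pδ + qδ′ − w with w ∈ span S. Then p, q > 0, 2pq = 1 + |w|², and sinh d(u,v) = |w|.

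The affine diagrams at δ are G̃ = G ∪ {β_G}, where the sets G partition S. Let δ_G = Σm_αα be the null vector of G̃ with smallest coefficient 1, and write δ_G = L_Gδ.

The edges at δ span the planes ⟨δ, δ′−y⟩, where y runs over the vertices of a polytope A = ∏A_G in span S. The simplex A_G is congruent to L_G times the standard alcove of G̃. That alcove is cut from a Weyl chamber by (ξ,y) ≤ 1, where ξ is a dominant root of norm 2.

The standard alcoves of Ẽ₆, Ẽ₇, Ẽ₈ have vertices of norm 4/3, 3/2, 1 respectively. Every other standard alcove of rank r has a vertex of norm at least r/4. Write diam A_G = L_G d_G √|G|. Then d_G² ≥ 1/8 always, and d_G² ≥ 1/4 unless G̃ has type E.

The component of u orthogonal to ⟨δ, δ′−y⟩ has length |w − qy|. Every edge contains a core point, so |w − qy| ≤ |w| for every vertex y of A. Hence q·diam A ≤ 2|w|. Using primes for the data at δ′, we likewise have p·diam A′ ≤ 2|w|. By Cauchy–Schwarz,

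$$8>\operatorname{diam}A\cdot\operatorname{diam}A'\ \ge\ \sum_{\alpha\in S}L_GL'_{G'}\,d_Gd'_{G'},\tag{3.1}$$

where G and G′ are the parts containing α.

We claim that each summand is at least 1/4. Put β = β_G and β′ = β′_{G′}. The root β is joined to the component of S containing α, and that component lies in G′. So

$$L_GL'_{G'}=-(\delta_G,\delta'_{G'})=m_\beta\sum_{x\in\tilde G'}m'_x\,c(\beta,x)\ \ge\ m_\beta .$$

By symmetry the product is also at least m′_{β′}. This proves the claim if neither diagram has type E.

Suppose G̃ has type E. It suffices to show L_G L′_{G′} ≥ 2. This is clear if m_β ≥ 2. Otherwise G = E_r, so G̃′ also has type E, and we may assume m′_{β′} = 1. Then G′ = G, and β is joined to a node with m′_x = 2. This proves the claim.

Now (3.1) gives n − 1 < 32. ∎

From now on v is a finite vertex and S is its set of n roots. We use Klein coordinates centred at v: the vector y ∈ span S stands for the ray through v − y. Let w be the coordinate of u, so that

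$$|w|<1 .$$

Put

$$s(y)=\frac{|y|^2}{1-|y|^2}=\sinh^2d(v,y),\qquad f(s)=\frac{\sqrt{1+s}-1}{\sqrt{1+s}+1}.$$

Thus f(sinh²d) = tanh²(d/2). For a core point y ≠ 0, the inequality d(u,y) ≤ d(u,v) reads 1 − (w,y) ≤ √(1−|y|²). Equivalently,

$$(w,\ y/|y|)\ \ge\ \sqrt{f(s(y))}.\tag{3.2}$$

For J ⊂ S, let F_J be the face at v spanned by the directions ω_j with j ∈ J. For a union C of components of S, let w_C be the projection of w to span C, and put **e(C) = |w_C|²**. The function e is additive, and e(S) < 1.

By (3.2), a core point y ∈ F_C gives e(C) ≥ f(s(y)). All finite vertices of F_C lie within distance artanh|w_C| of the point w_C. Hence also

$$e(C)\ge f(\sinh^2 d)\quad\text{if }F_C\text{ has two finite vertices at distance }d.\tag{3.3}$$

We will show that, with few exceptions, each node contributes at least 1/35 to e(S). We have f(s) ≥ j/35 exactly when s ≥ 140j/(35−j)². So the following values of s suffice.

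| j | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|---|---|---|
| s | 0.122 | 0.258 | 0.411 | 0.583 | 7/9 | 1 | 5/4 | 1.54 | 1.87 |

## 4. Local geometry at a finite vertex

The results of this section hold at every finite vertex.

A root γ ∉ S has the form γ = tv − λ, where t > 0 and λ is the weight on S with labels c(γ,α_i). Its half-space is (λ,y) ≤ t. For distinct roots γ, γ′ ∉ S,

$$|\lambda|^2=t^2+2,\qquad tt'=(\lambda,\lambda')+c(\gamma,\gamma').\tag{4.1}$$

Let λ^J be the projection of λ to span(S∖J). It is the weight on S∖J with the same labels. Put

$$\Delta_i=|\lambda|^2-|\lambda^{i}|^2=(\lambda,\omega_i)^2/|\omega_i|^2 .$$

Let y_i be the other end of the edge from v in direction ω_i. Call the node i *finite* or *ideal* according to the type of y_i. Say that γ *caps* i if its hyperplane passes through y_i. Every node has a cap, and a finite node has exactly one.

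**Lemma 4.1.**

(a) *If |λ^J|² < 2, then F_J contains a core point with s ≥ t²/(2−|λ^J|²).*

(b) *γ caps i if and only if |λ^i|² ≤ 2, that is, Δ_i ≥ t². In that case |y_i|² = t²/Δ_i.*

(c) *Every minimal indefinite subset L of S ∪ {γ} contains γ and all nodes capped by γ. So γ caps at most nine nodes.*

(d) *If p₋₁, p₀,…, p₁₀ is a simply laced path in S, no root caps all of p₁,…,p₈.*

*Proof.* The projection of γ orthogonal to S∖J has norm 2 − |λ^J|². So (a) and (b) follow from (F1) and (F2).

The set S ∪ {γ} is a basis of ℝ^{n,1}. It becomes semidefinite when γ or a capped node is deleted. Together with (F4), this gives (c).

For (d), note that |ω₃|² > 2 in A₉. Applying (b) to p₁ and to p₈ shows that γ is joined to none of p₁,…,p₈. Then L would be a path on ten nodes, contrary to (F4). ∎

Let θ_{ij} ≤ π/2 be the angle between ω_i and ω_j. Call the pair i, j *broken* unless F_{ij} is a triangle with at most one ideal vertex. Put

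$$\Phi(\theta)=f\Big(\frac{2\cos\theta}{1-\cos\theta}\Big)=\frac{1-\sin\theta}{\cos\theta}.$$

**Lemma 4.2.** *Let θ = θ_{ij}.*

(a) *If i, j is broken, then F_{ij} has a core point with s ≥ 2cos θ/(1−cos θ), so f(s) ≥ Φ(θ).*

(b) *If i and j are both ideal, then F_{ij} has a core point with s ≥ cot²(θ/2) ≥ 1.*

(c) *If i is ideal and F_{ij} is not a triangle, then F_{ij} has a core point with s ≥ 2.*

(d) *If i is ideal, then |y_j| ≥ cos θ.*

*Proof.* A side of F_{ij} not through v lies on a line (z,y) = cos φ, where |z| = 1 and 0 < φ < π/2. It contains a core point with s ≥ cot²φ. By (F3), z lies in the cone spanned by ω_i and ω_j. Also by (F3), the angle ψ between the normals of two such sides satisfies cos ψ ≤ cos φ₁ cos φ₂.

Suppose two such sides meet at y. Then

$$|y|^2=\frac{\cos^2\varphi_1+\cos^2\varphi_2-2\cos\varphi_1\cos\varphi_2\cos\psi}{\sin^2\psi}\ \ge\ \frac{2\cos\psi}{1+\cos\psi}.$$

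If y is ideal, then φ₁ + φ₂ = ψ, so one side has φ ≤ ψ/2. Whether y is finite or ideal, there is a core point with s ≥ 2cos ψ/(1−cos ψ). Since ψ ≤ θ, this proves (a) for non-triangles.

If i is ideal, the far side through y_i has its normal at angle φ from ω_i. If j is also ideal, then φ ≤ θ/2, because y_j satisfies the inequality of that side. This proves (b) and the rest of (a).

In (c), we are done if φ ≤ π/6. Otherwise consider the next side. It has ψ > φ, so its normal lies between z and ω_j. Hence ψ < π/3, which gives s ≥ 2.

Part (d) follows by projecting the edge i to the line of the edge j. ∎

**Lemma 4.3.** *In a component of rank m, adjacent nodes have cos²θ ≥ (m−1)/(2m). Nodes at distance two have cos²θ ≥ min(1/4, (m−2)/(3m)).*

*Proof.* The number cos θ_{ij} is minus the cosine between the projections of α_i and α_j orthogonal to the other roots of S.

Cut the edges of the path from i to j. Consider a path node lying in a piece with p nodes. By (N1), its norm drops to at most 1 + 1/p after projecting away the rest of that piece.

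For adjacent nodes this gives cos²θ ≥ pq/((p+1)(q+1)), where p + q = m. For a path i, k, j with reduced norms N_i, N_k, N_j, it gives

cos²θ ≥ 1/((N_iN_k−1)(N_jN_k−1)).

This is at least 1/4 if the middle piece has two or more nodes. Otherwise it is at least pq/((p+2)(q+2)), where p + q = m−1. ∎

For adjacent nodes k, k+1 covered by (2.1), we have cot²θ = p, where p = k g_{k+1}. If such a pair is broken, Lemma 4.2(a) gives a core point with

$$s>4p,\qquad f(s)\ge\Psi(p):=\frac{\sqrt{p+1}-1}{\sqrt p}.\tag{4.2}$$

**Lemma 4.4.** *Let W ⊂ S be connected. Then at least one of the following holds.*

1. *One root caps all of W.*
2. *W contains a broken adjacent pair.*
3. *W contains a* hinge*: an ideal node a with finite neighbours i, j ∈ W whose caps are distinct and both cap a.*

*At a hinge, the pair i, j is broken. Moreover, i and j lie in different affine diagrams at y_a, and these diagrams contain their respective caps.*

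*Proof.* Suppose 2 fails. Then each adjacent pair has a common cap, namely the third side of its triangle, and no two ideal nodes are adjacent. If the neighbours of each ideal node have equal caps, then 1 follows by connectedness. Otherwise 3 holds.

At a hinge, F_{ij} is not a triangle, since its third side would cap both i and j. The cap β of i lies in an affine diagram at y_a, of which it is the only node outside S. That diagram contains i, because (S∖{i}) ∪ {β} is elliptic. The same applies to j. ∎

**Lemma 4.5.** *Let a ≥ 10 be an ideal node of a component A_m, B_m or D_m, with a ≤ m−2 in types B and D. Then the cone on ω_{a−2}, ω_{a−1}, ω_a contains a core point with*

$$s\ \ge\ |\omega_a|^2\,\min\big(|\omega_{a-2}|^2,\ 11.6\,(1-2/a)\big).$$

*Proof.* The nodes 1,…,a−1 form a component A_{a−1} of S∖{a} of rank at least 9. Its affine diagram at y_a must therefore be the cycle Ã_{a−1}. The root β closing this cycle has λ = ω₁ + ω_{a−1} + cω_a for some label c. Since β caps a, (2.1) gives t = (1+c)|ω_a|.

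- If c = 0, replacing node a−2 by β gives an isomorphic diagram with β in position a−2. So s(y_{a−2}) = t²|ω_{a−2}|².
- If c = 1, the same holds for node a−1. So s(y_{a−1}) = 4|ω_a|²|ω_{a−1}|² ≥ |ω_a|²|ω_{a−2}|².
- If c ≥ √2, apply Lemma 4.1(a) with J = {a−2, a}. Here 2 − |λ^J|² = a/(2(a−2)), and 2(1+√2)² > 11.6. ∎

## 5. Components not capped by one root

Call a component of S *simplicial* if one root caps all its nodes. A simplicial component has rank at most 9.

**Proposition 5.1.** *A non-simplicial component X of rank m satisfies e(X) ≥ min(m,34)/35. If m ≥ 37 and S has no component A₂, then e(X) ≥ 1.*

By Lemma 4.4, X has a broken pair at distance at most two. For m ≤ 6, Lemma 4.3 gives cos²θ ≥ 1/9, so Φ ≥ 0.1715 > 6/35. For 7 ≤ m ≤ 9 it gives cos²θ ≥ 5/21, so Φ ≥ 0.26 > 9/35. It remains to treat types A, B and D with m ≥ 10.

### Type A

Put N = m+1, and write w_X = (w₁,…,w_N) with Σw_i = 0. A vector in the cone on ω₁,…,ω_j is obtained by subtracting the mean from a vector supported on the first j coordinates. Subtracting the mean multiplies the norm by at least g_j. So by (3.2) and Cauchy–Schwarz, a core point in this cone gives

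$$w_1^2+\dots+w_j^2\ \ge\ g_j\,f(s).\tag{5.1}$$

The symmetric statement holds at the other end.

**Ranks 10 and 11.** A broken adjacent pair, or a hinge a with 3 ≤ a ≤ m−2, gives cos²θ ≥ 7/18. Then e(X) > 0.34.

If both 2 and m−1 are hinges, their broken pairs have cos²θ ≥ 4/15 and Φ ≥ 0.278. Then (5.1) at both ends gives e(X) > 0.4.

Otherwise, by Lemmas 4.4 and 4.1(c) and symmetry, m = 10, the node 9 is a hinge, and one root caps 1,…,9. This root forms E₈⁺⁺ with these nodes, and an affine diagram with 1,…,8. So λ = ω₃, which gives s(y₁) = 5/11. Hence

e(X) ≥ (10/11)·f(5/11) + (8/11)·0.278 > 0.287 > 10/35.

**Ranks 12 to 21.** Put k = ⌊m/2⌋ − 3. By Lemma 4.1(d), the nodes k,…,k+7 contain a broken adjacent pair or a hinge. The broken pair has

cos²θ ≥ k(N−k−2)/((k+2)(N−k)).

This gives e(X) ≥ 0.402 for 12 ≤ m ≤ 14, e(X) ≥ 0.447 for m = 15, and e(X) ≥ 0.471 for m = 16. These suffice.

Now let 17 ≤ m ≤ 21. By (4.2), a broken adjacent pair gives e(X) ≥ 0.59 for m = 17 and e(X) ≥ 0.61 for m ≥ 18. The hinge a = 9 in A₁₇ gives cos θ = 4/5, so e(X) ≥ 1/2. For every other hinge we may assume a ≥ 10 by symmetry. Lemma 4.5 then gives s ≥ 16, so e(X) > 0.6.

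**Ranks at least 22.** Apply Lemmas 4.1(d) and 4.4 to the nodes 3,…,10. There is either a broken pair k, k+1 with 3 ≤ k ≤ 9, or a hinge a with 4 ≤ a ≤ 9. At a hinge, apply Lemma 4.5 with the numbering reversed.

By (5.1), w₁² + … + w₁₁² is at least the smallest of the numbers

$$g_{k+1}\Psi(kg_{k+1})\quad(3\le k\le9),\qquad g_{a+2}\,f\big(ag_a\min((a+2)g_{a+2},\,9)\big)\quad(4\le a\le9).$$

The same bound holds for the last eleven coordinates. Each of these numbers increases with m. Evaluating them gives the following bounds, which prove the proposition in type A.

| m at least | 22 | 26 | 30 | 32 | 34 | 37 |
|---|---|---|---|---|---|---|
| e(X) at least | 0.73 | 0.836 | 0.912 | 0.944 | 0.972 | 1.004 |
| smallest term | a=9 | k=9 | k=9 | k=9 | k=9 | k=3 |

### Types B and D

**Ranks 10 to 17.** The last ten nodes contain a broken pair at distance at most two. It has

cos²θ ≥ min((m−9)/(m−7), (1−2/m)²).

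This gives e(X) ≥ 0.317 for m ≥ 10, e(X) ≥ 0.414 for m ≥ 11, and e(X) ≥ 0.577 for m ≥ 15. These suffice.

**A late core point.** Let m ≥ 18. We claim that one of the following holds.

- **(L1)** There is a broken pair l, l+1 with m−6 ≤ l ≤ m−3. If S has no component A₂, then l ≥ m−5.
- **(L2)** There is an ideal node a with m−8 ≤ a ≤ m−2.

By Lemma 4.4, we may assume that the nodes m−5,…,m−2 are finite and have a common cap γ.

Since |λ^{m−2}|² < 2, at most one of the nodes 1,…,m−3 has a nonzero label, and it is 1, 2, m−4 or m−3. Since |λ^{m−5}|² < 2, at most one of the last five nodes has a nonzero label. That label is 1, and it sits at m−4 or at a spin node. Such a label exists, because the connected set L of Lemma 4.1(c) contains γ and m−2 and has at most ten nodes.

If the label is at m−4, then |λ^{m−2}|² < 2 leaves no room for any other label. So λ = ω_{m−4} and t² = m−6 = Δ_{m−6}. Thus the node m−6 is ideal.

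If the label is at a spin node, it contributes 5/4 to |λ^{m−5}|². So λ is a spin weight plus μ, where μ is zero or an end weight of a component A₁ or A₂. In these three cases 4t² equals m−8, m−6 and m−16/3. Also 4Δ_i = i for i ≤ m−2. The first two cases give (L2). In the third, γ does not cap m−6, so the pair m−6, m−5 is broken. This proves the claim.

**Ranks 18 to 28.** Case (L1) gives e(X) ≥ Ψ(m−6). This exceeds 0.75 for m ≥ 18 and exceeds 0.8 for m ≥ 27. In case (L2), Lemma 4.5 gives e(X) ≥ f(80) = 0.8. These suffice.

**An early core point.** Let m ≥ 29. For y in the cone of X, let σ be the sum of the coordinates of y/|y|. We claim that some core point, supported on the first 16 coordinates, satisfies one of the following.

- **(E1)** s ≥ 4k and σ² ≤ k+1, where 3 ≤ k ≤ 9.
- **(E2)** s ≥ 52 and σ² ≤ 11.
- **(E3)** s = 9a−1 and σ² = (3a+5)²/(9a−1), where 4 ≤ a ≤ 9.

Consider the nodes 3,…,10. A broken adjacent pair gives (E1), by (4.2). Otherwise there is a hinge a with 4 ≤ a ≤ 9. Let β and γ be the caps of a−1 and a+1.

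The affine diagram containing γ also contains the nodes a+1,…,m, so it has type B̃, C̃ or D̃. With c = c(γ,α_a), the possibilities are:

1. λ = cω_a + √2·ω_{a+1}, with t = (c+√2)√a.
2. λ = cω_a + ω_{a+1} + μ, where μ has norm 1 and lies outside X, with t = (c+1)√a.
3. λ = cω_a + ω_{a+2}, with t = (c+1)√a.

In cases 1 and 2 with c = 0, we get s(y_{a+2}) = a(a+2). In those cases with c ≥ 1, Lemma 4.1(a) with J = {a, a+2} gives s ≥ (1+√2)²a and s ≥ 8a respectively. So s ≥ 5.8a and σ² ≤ a+2 in every case. This gives (E1) with k = a+1 if a ≤ 8, and (E2) if a = 9.

In case 3 with c ≥ 1, take J = {a, a+1}. This gives (E1) with k = a.

There remains case 3 with c = 0. Write β = t′v − λ′ and c′ = c(β,α_a). The weight λ′ has no labels on a+1,…,m. Hence

(λ′,ω_a) = t′√a and (λ′,ω_{a−1}) = t′√a − c′.

Since a−1 is finite, t′√a − c′ > t′√(a−1).

If c′ ≥ 1, it follows that t′² > 4(a−1). Also |λ′^{a−1}|² ≥ 1, because of the label at a. So y_{a−1} satisfies (E1) with k = a−1.

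If c′ = 0, consider

$$y=a^{-1/2}\big(1^{a-1},(1/3)^8,0,\dots,0\big).$$

It lies on β, on γ, and on all roots of S except a−1 and a+7. Also |y|² = 1 − 1/(9a) < 1. By (F1) it is a vertex of P, and it satisfies (E3). This proves the claim.

**Ranks at least 29.** By (4.2) and Lemma 4.5, there is a late core point whose first l coordinates are equal and which has f(s) ≥ ρ′². We may take

- l = m−6 and ρ′² = Ψ(l) in case (L1), with l = m−5 instead if S has no component A₂;
- l = m−10 and ρ′² = f(10(m−8)) in case (L2).

Let z and z′ be the unit directions of the early and late points. Take σ and ρ² = f(s) at the extreme values allowed by (E1)–(E3). Then

(w,z) ≥ ρ, (w,z′) ≥ ρ′, and (z,z′) ≤ κ := σ/√l.

Pair w with (ρ−κρ′)z + (ρ′−κρ)z′. Both coefficients are positive in every case below. Cauchy–Schwarz gives

$$e(X)\ \ge\ \rho^2+\frac{(\rho'\sqrt l-\rho\sigma)^2}{l-\sigma^2}.$$

The table gives lower bounds for the minimum of this expression over the fourteen early cases. The minimum always occurs at (E1) with k = 9 or at (E3) with a = 9. The late data for a given m remain valid for every larger m.

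| m at least | 29 | 33 | 34 | 37, no A₂ |
|---|---|---|---|---|
| (L1) | 0.923 | 0.963 | 0.9716 | 1.002 |
| (L2) | 0.921 | 0.966 | 0.976 | 1.003 |

Since 32/35 < 0.915 and 34/35 < 0.9715, Proposition 5.1 follows. ∎

## 6. Simplicial components

Suppose γ caps every node of a union C of components. Write λ = ν + μ, with ν supported in C and μ supported outside C. Then ν is nonzero on each component of C. For a finite node i ∈ C,

$$s(y_i)=\frac{t^2}{2-|\nu^i|^2-|\mu|^2}.\tag{6.1}$$

Call i *forked* if |ν^i|² ≥ 1.

**Lemma 6.1.** *Let C be connected, of rank r ≥ 2, with no forked node. Then some node i has |ν^i|² = 1 − 1/r, and one of the following holds.*

(a) *ν is an end weight of A_r, and Δ_i = 1/(r(r+1)).*

(b) *|ν|² = 1, and Δ_i = 1/r.*

(c) *r = 2 and |ν|² > 1.44; or C = H₃ and |ν|² > 1.8; or C = H₄ and |ν|² > 5.*

*Proof.* All labels are 0 or 1, which settles r = 2. For r ≥ 3 there is only one nonzero label. By (N1), deleting any unlabelled leaf leaves a simply laced path labelled at an end. So C is A_r, B_r, D_r (including D₃ = A₃), H₃ or H₄, labelled at the end of its tail. ∎

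For a finite type Y with highest root ξ, let M₁ > M₂ be the two largest norms of the alcove vertices ω_i/(ξ,ω_i). We need the following standard values, for the types Y in (F4).

- For E₈, M₁ = 1 and M₂ = 8/9.
- Otherwise M₁ is at least 5/4 in rank 5, at least 4/3 in rank 6, and at least 3/2 in ranks 7 and 8.
- In ranks 5 and 6, M₁ < 2. In ranks 7 and 8, M₂/M₁ ≥ 2/3.

If C = Y and ν = ξ, the points y_i are t times the alcove vertices. So t²M₁ ≤ 1, and

$$\text{some finite }y_i\text{ has }|y_i|^2=t^2M_1\text{ if }t^2M_1<1,\text{ and }|y_i|^2=M_2/M_1\text{ otherwise.}\tag{6.2}$$

**Lemma 6.2.** *Let μ = 0 and r = |C| ≥ 2. Then e(C) ≥ f(0.3). If r ≥ 6, then e(C) ≥ f(1). If r ≥ 7 and C ∪ {γ} is not E₈⁺⁺, then e(C) ≥ f(2).*

*Proof.* The face F_C is the Coxeter simplex with diagram L = C ∪ {γ}. By (3.3), we may compute edge lengths at any of its finite vertices.

If r ≥ 6, then L = Y⁺⁺. At the vertex Y + A₁, the extending node has t² = 1/2, and its weight on Y is ξ. Now (6.2) gives the assertions.

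Let r ≤ 5. If the simplex has two ideal vertices, use Lemma 4.2(b).

Suppose it has exactly one ideal vertex, L∖{α}. Choose a neighbour x of α, and work at the finite vertex L∖{x}. There x caps the ideal node α, so t² ≥ |ω_α|² ≥ 1/2. Any other edge of the simplex at this vertex has s ≥ t²/(3/2) ≥ 1/3.

Finally, each compact simplex diagram has a node whose weight on the remaining nodes has norm greater than 2.6. To find it in the list [H, §6.9], delete a node so that the rest is connected and keeps the largest edge label. Then t² > 0.6, so s > 0.3. ∎

**Proposition 6.3.** *Let O be the union of all components entirely capped by a root γ. Then e(O) ≥ (|O|−3)/35.*

*Proof.* Put r = |O| ≤ 9 and take C = O. We may assume r ≥ 4. By Lemmas 4.2(b) and 6.2, we may also assume that O has at most one ideal node and that μ ≠ 0.

We first note a general fact:

(∗) If C ∪ {γ} = Y⁺⁺, then μ = 0.

Indeed, γ lies in Ỹ and caps the remaining node. So Ỹ is a component of a semidefinite diagram that contains the support of μ. In the present case, (∗) and Lemma 4.1(c) give r ≤ 8.

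*Case 1: no finite node is forked.* Then O is connected. Otherwise we could keep two labelled nodes in different components and delete some other finite node, which would be forked.

If O has an ideal node, Lemmas 4.2(d) and 4.3 give a neighbour with s ≥ (r−1)/(r+1). This suffices.

Otherwise Lemma 6.1 applies. In (a), the inequalities 0 < t² < Δ_i give 1 + 1/(r+1) < |μ|² < 1 + 1/r, contrary to (N2). In (b), (N2) gives t² = |μ|² − 1 ≥ 1/6, so s ≥ 2. In (c), t² > 3, so s > 3/2.

*Case 2: some finite node i is forked.* Then |μ|² < 1, so μ is an end weight of a component A_k. Put x = |ν|² − 1, so that t² = x − 1/(k+1).

Some node of this A_k is not capped by γ. Hence t² > 1/(k(k+1)), that is, x > 1/k. By (6.1),

$$s(y_i)\ \ge\ (k+1)x-1\ >\ x .$$

For r = 4, (N2) gives x ≥ 1/5. For r = 5, either x ≥ 3/10, or x = 1/4 and s ≥ 1/2. These suffice.

For 6 ≤ r ≤ 8, (N2) gives x ≥ 1/3. The following three cases also suffice.

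- If x = 1/3, then r = 6 and s ≥ 2/3.
- If x = 1/2, then s ≥ 1.
- If x ≥ 3/5, then s ≥ 4/5.

By (2.1), (N1) and the tables of fundamental weights, only the following weights remain. Sums of diagrams carry end weights.

- For 1/3 < x < 1/2: A₁+A₆, A₁+A₇, A₂+A₄, and ω₂ on A₆.
- For 1/2 < x < 3/5: A₂+A₆, A₃+A₄, A₃+A₅, and ω₂ on A₈.

Delete the far end of the longest path. This leaves norm at least 4/3 in the first list and at least 3/2 in the second. The deleted node is capped, so k ≤ 2 in the first list and k = 1 in the second. Both conclusions contradict x > 1/k. ∎

We next show that a loss of this kind occurs for at most one root.

Call a component A₁ with an ideal node a *spike*. For every other simplicial component X, fix a root γ capping it, and take C = X. Call X *special* in either of these cases:

- X = E₈, ν is its highest root, and μ is the end weight of a component A₁;
- X = E₇, ν is its minuscule weight, and μ is an end weight of a component A₃.

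Writing A_k for this second component, we have t² = 1/(k+1) in both cases.

Call X *regular* if it is not special and

$$t^2\ge1-|\mu|^2\qquad\text{and}\qquad t^2\ge 1/12.\tag{R}$$

Otherwise call X *irregular*. An irregular component has t < 1.

**Proposition 6.4.** *A regular component X of rank r satisfies e(X) ≥ r/35.*

*Proof.* From (R) and (4.1) we get t² ≥ (|ν|²−1)/2. If |ν|² = 1, then (N2) gives t² ≥ 1/6.

*Rank 1.* The node is finite, and |y_i|² = t²/|ν|². This is at least 1/6 when |ν|² is 1/2 or 1. It is at least 0.118 when |ν|² ≥ τ²/2. So s > 0.13.

*Ranks 2 to 6.* A finite forked node has s ≥ 1, by (6.1) and (R). Two ideal nodes also give s ≥ 1. Assume that neither occurs.

Suppose there is an ideal node. By Lemmas 4.2(d) and 4.3, a neighbour has s ≥ (r−1)/(r+1). This suffices for r ≤ 4. For r = 5 or 6, some neighbour has cos²θ ≥ 1/2 and hence s ≥ 1, unless the ideal node is an end of A_r. In that case no other node is forked, which forces ν to be an end weight. Then t² ≤ 1/30, contrary to (R).

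If there is no ideal node, use Lemma 6.1. In (a), |y_i|² ≥ r(r+1)/12 ≥ 1/2. In (b), |y_i|² ≥ r/6. In (c), (6.1) and (R) give s ≥ t²/(t²+1/r), which exceeds 0.3, 0.54 and 0.88 for r = 2, 3 and 4. All of these suffice.

*Ranks 7 to 9.* Suppose |ν|² > 2. Then X ∪ {γ} = Y⁺⁺, and μ = 0 by (∗). If Y = E₈, then X is A₉ or D₉ and t² is 1/10 or 1/4, contrary to (R). So Lemma 6.2 gives e(X) ≥ f(2), which suffices.

Now suppose |ν|² ≤ 2, so that X ∪ {γ} is elliptic or affine.

If ν is the highest root, then t² = |μ|² ≥ 1/2. So M₁ ≤ 2, and X is one of the types in (F4). For X = E₈ we have t² ≥ 2/3, since X is not special. In every case (6.2) gives s ≥ 2.

If ν is the minuscule weight of E₇, then t² = |μ|² − 1/2 ≥ 1/4. Since X is not special, t² ≥ 3/10. The two smallest values of Δ_i are 1/2 and 9/14. So some finite node has |y_i|² ≥ 3/5, which gives s ≥ 3/2.

In all remaining cases some Δ_i is less than t², which is impossible. Up to diagram symmetry, they are as follows.

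| X and ν | min Δ_i at most | t² at least |
|---|---|---|
| A_r with ω₁ | 1/56 | 1/12 |
| A_r with ω₂, ω₃ or √2·ω₁ | 9/56 | 1/4 |
| A₇ with ω₄; B_r or D_r with √2·ω₁ | 2/7 | 1/2 |
| B_r or D_r with ω₁ | 1/7 | 1/6 |
| D₇ or D₈ with a spin weight | 1/4 | 3/8 |

∎

**Proposition 6.5.**

(a) *An irregular component has a finite node.*

(b) *If the irregular components do not all have the same cap, their union C satisfies e(C) ≥ |C|/35.*

*Proof.* (a) Suppose a labelled node j is ideal. Then 1 > t² ≥ c_j²|ω_j|². So c_jω_j is an end weight in type A, and t² ≥ 1/2. If this holds for every labelled node, then |ν|² ≤ 2 and so μ ≠ 0. Then X is regular.

(b) Let X and X′ be irregular, with caps γ ≠ γ′ and t ≥ t′. Since 0 < tt′ < 1, (4.1) gives tt′ = (λ,λ′). So the supports of λ and λ′ share a component Y.

Suppose Y = X. Then λ′ has a nonzero label at some j ∈ X, so

tt′ ≥ (λ,ω_j) ≥ t|ω_j|.

Hence t′² ≥ 1/2. Since μ′ ≠ 0, the component X′ satisfies (R). It is therefore special, of type E₈, and X is the A₁ in the support of λ′. That node has Δ′ = 1/2 = t′², so X is a spike. This is a contradiction.

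So Y ≠ X. Let k be the rank of Y. By (N1),

t² ≥ tt′ ≥ 1/(k+1) ≥ 1 − |μ|².

If k ≤ 11, this also gives t² ≥ 1/12. If k ≥ 12, then (N1) and (N2) give

$$t^2\ \ge\ \frac16-\frac1{k+1}>\frac1{12}.\tag{6.3}$$

Thus X satisfies (R), so it is special. Then Y = A_k and t² = 1/(k+1), which forces t′ = t. By symmetry, X′ is special of the same type.

It follows that all irregular components are special of one type, and that their caps are pairwise distinct. Take two of them, X and X′. Choose i ∈ X and j ∈ X′ with

(|y_i|², |y_j|²) = (4/9, 4/9) for E₈, and (1/2, 7/18) for E₇.

The point y_i + y_j lies on γ, on γ′ and on all roots of S∖{i,j}. Its norm is 8/9, so by (F1) it is a vertex with s = 8. Hence e(X) + e(X′) ≥ 1/2. Averaging over pairs gives at least 1/4 > 8/35 per component. ∎

## 7. Proof of the theorem

Suppose n ≥ 38. By Proposition 3.1, the farthest core point is a finite vertex. We show that e(S) ≥ 1, which contradicts |w| < 1.

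If irregular components exist and all have the same cap γ₀, let O be the union of all components entirely capped by γ₀. Otherwise let O be empty. Let I be the set of spikes outside O. We claim that

$$e(O\cup I)\ \ge\ (|O|+|I|-3)/35.\tag{7.1}$$

Any two spikes contribute at least f(1), by Lemma 4.2(b). So e(I) ≥ |I|/35 unless |I| = 1. By Proposition 6.3, it remains to treat the case where I = {a} and O is nonempty.

In that case choose a finite node j ∈ O, using Proposition 6.5(a). Its only cap γ₀ does not cap a, so F_{aj} is not a triangle. Lemma 4.2(c) gives

$$e(O\cup I)\ge f(2)>9/35.\tag{7.2}$$

This proves (7.1).

**Case 1: every component has rank at most 34.** By Propositions 5.1, 6.4 and 6.5, the components outside O ∪ I contribute at least 1/35 per node. With (7.1), this gives e(S) ≥ (n−3)/35 ≥ 1.

**Case 2: some component X has rank m ≥ 35.** Put R = S∖X. If |R| ≤ 1, then m ≥ 37 and S has no component A₂. So e(X) ≥ 1 by Proposition 5.1.

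Let |R| ≥ 2. Since e(X) ≥ 34/35, it suffices to show that e(R) ≥ 1/35. This is already known if R contains a non-simplicial component, a regular component, two spikes, or irregular components with different caps. It also follows whenever (7.2) applies. So we may assume R = O.

If γ₀ is not joined to X, Lemma 6.2 gives e(R) ≥ f(0.3) > 1/35.

Otherwise (N1) and (N2) give t² ≥ 1/6 − 1/36 = 5/36, as in (6.3), and |μ|² ≥ 35/36. By (6.1), a finite node of O has s ≥ 5/37 > 0.122. So again e(R) ≥ 1/35.

In both cases e(S) ≥ 1. This contradiction proves the theorem. ∎
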